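\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Driven Lorentz gases in higher dimensions]{Driven Lorentz gases in higher dimensions:\\ Physical measures, statistical stability and Ohm's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

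\begin{abstract}
We consider periodic Lorentz gases with finite horizon in dimension $d\ge3$, driven out of equilibrium by a small force between collisions and a small impulse at collisions. We prove that there is a unique physical measure, that its basin has full volume, and that it tends to Liouville measure as the perturbation vanishes. For a weak electric field with a Gaussian thermostat we derive Ohm's law and the Einstein relation, and we show that the steady state is singular. These laws were obtained in the plane by Chernov, Eyink, Lebowitz and Sinai. No assumption is made on the complexity of the singularities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In 1905, Lorentz \cite{L05} proposed to describe conduction in a metal by a point particle bouncing off a fixed array of convex bodies. Under an electric field $E$ the energy of the particle is unbounded, so one adds a Gaussian thermostat \cite{MH87}. The motion between collisions is then
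\begin{equation}\label{eq.thermo}
\dot q=v,\qquad \dot v=E-\la E,v\ra v,\qquad |v|=1 .
\end{equation}
For periodic \emph{planar} arrays with finite horizon, Chernov, Eyink, Lebowitz and Sinai \cite{CELS93} constructed the steady state for small $E$ and proved that its current obeys Ohm's law. Their theorem has been extended to general small forces and to perturbed reflection laws \cite{C01,CZZ13,DZ13}, always in the plane; see the survey \cite{D14}.

In dimension $d\ge3$, hyperbolicity of \eqref{eq.thermo} was studied by Wojtkowski \cite{W00}. To our knowledge, the existence of a steady state has remained open, and with it Ohm's law. The published results concern the system at equilibrium, which has a smooth invariant measure. Ergodicity is proved in \cite{SC87,BCST02} for algebraic scatterers. Ergodicity and exponential mixing are proved in \cite{BBT08,BT08} under a bound on the \emph{complexity}, the number of smooth branches of the $n$th iterate that meet at a point. Complexity can grow exponentially \cite{BT12}, and the bound does not seem to have been verified in a concrete example; see \cite{Sz17,Ex26}. The function spaces used for planar perturbations have no counterpart there either \cite[Problem~8.12]{DL26}. In this work we construct the steady state and derive Ohm's law in every dimension, for every smooth dispersing array with finite horizon.

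Our setting resembles that of Alves and Bahsoun \cite{AB24}, who studied impulsive perturbations of the Lorenz attractor. An impulse may destroy the invariant structures of the unperturbed system. However, it preserves the cones and the form of the singularity of the return map, which is a smooth function of powers of the distance to the singular set. Physical measures and their stability can then be deduced from conditions of Pesin and Sataev \cite{P92,S92} that hold uniformly in the perturbation. In \cite{AB24} the structure that is given up is the stable foliation. Here it is the invariant volume, and what survives is a singularity of Lorenz type, with exponent $1/2$, on one side of each grazing collision.

The main difficulty is the condition called (H4) in \cite{AB24}, which bounds the part of an unstable disk that lands near the singular set. It does not follow from \cite{S92} in our setting. In the plane, the large expansion at a grazing collision pays for the cut \cite{C99}. In higher dimensions that expansion acts in one direction only. We show that it still pays for the cut, if the shape of a small unstable disk is measured by a suitable combination of all its intrinsic volumes. The combination is modelled on the systems of inequalities of Eskin, Margulis and Mozes \cite{EMM98}.

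The next three subsections give the definitions and the main results, Theorem~\ref{th.main} and Theorem~\ref{th.ohm}.

\subsection{Physical measures}
Let $Y$ be a semiflow, not necessarily continuous, on a compact manifold with boundary. The \emph{basin} of a probability measure $\nu$ is the set of points $x$ such that
$$
\lim_{t\to\infty}\frac1t\int_0^t\phi(Y_sx)\,ds=\int\phi\,d\nu\quad\text{for every continuous $\phi$.}
$$
The measure is \emph{physical} if its basin has positive volume. If the basin has full volume, there is no other physical measure.

\subsection{Driven Lorentz gases}
Fix $d\ge3$ and let $\Sp$ be the unit sphere of $\R^d$. The \emph{scatterers} form a locally finite, $\Z^d$-periodic family of pairwise disjoint compact convex bodies. Their boundaries are $C^\infty$, with outer normal $n$ and positive definite second fundamental form. We assume \emph{finite horizon}: every straight line meets the interior of a scatterer. For a scatterer $O$, set
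$$
M_O=\{(q,v)\in\partial O\times\Sp:\la v,n(q)\ra>0\},\qquad M=\bigcup_O M_O .
$$
A \emph{force} is a map $F:\R^d\times\Sp\to\R^d$, periodic in $q$, with $F(q,v)\perp v$. An \emph{impulse} is a map $\varphi$ that commutes with $\Z^d$ and is a diffeomorphism of each $\overline{M_O}$. Between collisions the particle obeys
\begin{equation}\label{eq.force}
\dot q=v,\qquad \dot v=F(q,v).
\end{equation}
When it reaches a scatterer in the state $(q,v)$, it jumps to $\varphi(q,v-2\la v,n\ra n)$. We disregard the null set of trajectories with a tangential collision. Taking positions modulo $\Z^d$, we obtain a semiflow $Y$ on a compact phase space, the \emph{driven Lorentz gas}. Thermostatted electric fields and magnetic fields are examples of forces. No reversibility is assumed.

\begin{maintheorem}\label{th.main}
If $(F,\varphi)$ is sufficiently $C^4$-close to $(0,\id)$, then the driven Lorentz gas has an invariant physical measure $\nu$ whose basin has full volume. Moreover,
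\begin{enumerate}
\item there is $J\in\R^d$ such that $(q(t)-q(0))/t\to J$ for Lebesgue almost every and for $\nu$ almost every initial condition;
\item $\nu$ tends to Liouville measure in the weak* topology as $(F,\varphi)\to(0,\id)$ in $C^4$.
\end{enumerate}
\end{maintheorem}

We call $J$ the \emph{current}. The return map is exponentially mixing in the steady state; see Proposition~\ref{pr.measure}.

\subsection{Ohm's law}
Let $\mu_0$ be the probability measure on $M/\Z^d$ proportional to $\la v,n\ra\,dq\,dv$. For the unperturbed gas, let $\bar\tau$ be the mean free path and $q_k$ the position of the $k$th collision. The \emph{diffusion matrix} is
\begin{equation}\label{eq.D}
\mathbf D=\lim_{k\to\infty}\frac1{2k\bar\tau}\int(q_k-q_0)\otimes(q_k-q_0)\,d\mu_0 .
\end{equation}

\begin{maintheorem}\label{th.ohm}
The limit \eqref{eq.D} exists and is positive definite. For the dynamics \eqref{eq.thermo} with specular reflections, the current satisfies
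$$
J(E)=(d-1)\,\mathbf D E+o(|E|),\quad\text{as $E\to0$.}
$$
For small $E\ne0$, the physical measure is singular with respect to volume.
\end{maintheorem}

The linearity is Ohm's law, and the value $(d-1)\mathbf D$ of the conductivity is the Einstein relation. We do not address infinite horizon, strong fields, or the differentiability of $J$ at $E\neq0$.

\section{Piecewise hyperbolic maps with folds}\label{se.abstract}

This section treats an abstract class of maps that will contain our return maps. Set $m=d-1$ and $\mathcal L=\{(v,p)\in\Sp\times\R^d:p\perp v\}$, with the metric induced by $\R^{2d}$. We call $v$ the \emph{direction} of a point, and a tangent vector \emph{vertical} if it does not move $v$. Let $\Sigma$ be a disjoint union of countably many bounded open sets $\Sigma_i\subset\mathcal L$ with convex fibres. The group $\Z^d$ permutes the indices with finitely many orbits and preserves all the data below.

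We consider maps $T=T_\omega$ indexed by a compact metric space $\Omega$. All constants are independent of $\omega$. The letter $C$ denotes a constant that may change, and $\asymp$ means equality up to a bounded factor.

\begin{enumerate}
\item[(F1)] There is $\delta:\Sigma\to[0,\delta_*]$, continuous in $(\omega,y)$ and uniformly Lipschitz along paths, such that $T:\{\delta>0\}\to\Sigma$ is a $C^2$ local diffeomorphism. On each $\Sigma_i$ we have $\delta\ge\min\{\delta_*,|u_1|,\dots,|u_\ell|\}$. The functions $u_j$ are defined near $\overline{\Sigma_i}$, continuous in $(\omega,y)$, uniformly Lipschitz, and uniformly $C^2$ on $\{|u_j|<\delta_*\}$.

\item[(F2)] Locally $T=\pi_+\circ\pi_-^{-1}$, where $\pi_\pm$ are defined on an open subset of $\R^{2m}$, have first and second derivatives bounded by $C$, and satisfy
$$
|D\pi_-\,e|+|D\pi_+\,e|\ge|e|/C,\qquad|\det D\pi_-|\ge(\delta\circ\pi_-)^{1/2}/C .
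$$

\item[(F3)] There are $\kappa>0$ and a continuous quadratic form $Q$ over $\overline\Sigma$, independent of $\omega$, with $Q(\xi)\le-2\kappa|\xi|^2$ for vertical $\xi$ and
$$
Q(DT\xi)-Q(\xi)\ge2\kappa\,(|\xi|^2+|DT\xi|^2)\quad\text{for all $\xi$.}
$$
Call an $m$-plane \emph{unstable} if $Q\ge\kappa|\cdot|^2$ on it. Where $|u_j|<\delta_*$, the restriction of $Du_j$ to any unstable plane has norm at least $1/C$.

\item[(F4)] Near any $(\omega_0,y_0)\in\Omega\times\overline{\Sigma_i}$, after renumbering, the domain of $T$ is the union of
$$
R_0=\{u_1,\dots,u_l>0\},\qquad R_j=\{u_1,\dots,u_{j-1}>0>u_j\},\quad1\le j\le l,
$$
where $l\ge0$ and $u_1,\dots,u_l$ vanish at $(\omega_0,y_0)$. We have
$$
T=\Psi_0\ \text{ on }R_0,\qquad T=\Psi_j(|u_j|^{1/2},G_j)\ \text{ on }R_j .
$$
Here $\Psi_0$ and $G_j$ are $C^1$ near $y_0$. For $j\geq1$, $\Psi_j$ is $C^1$ up to the value $0$ of its first variable, and $\partial_1\Psi_j\ne0$. These maps depend continuously on $\omega$ in the $C^1$ topology.
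\end{enumerate}

Condition (F4) plays the role of (L4) in \cite{AB24}. From (F2) we get
\begin{equation}\label{eq.H1}
\|DT\|\le C\delta^{-1/2},\qquad\|D^2T\|\le C\delta^{-3/2}.
\end{equation}
By (F3), there is $\lambda\in(0,1)$ such that
\begin{equation}\label{eq.lambda}
Q(DT\xi)\ge\max\{\lambda^{-2}Q(\xi),\lambda^2Q(\xi)\}.
\end{equation}
For an unstable plane $P$, set $|\xi|_P=(-\min_{e\in P}Q(\xi+e))^{1/2}$. The vertical plane is a complement of $P$ on which $Q$ is uniformly negative. Hence $|\cdot|_P$ is a seminorm and $|\xi|_P\asymp\dist(\xi,P)$. By \eqref{eq.lambda},
\begin{equation}\label{eq.quot}
|DT\xi|_{DT(P)}\le\lambda|\xi|_P .
\end{equation}

\subsection{Fronts}
A \emph{front} is the graph $W\subset\Sigma_i$ of a $C^2$ section $f$ over an open set $V\subset\Sp$ such that
$$
Q(\dot\gamma)>\kappa|\dot\gamma|^2\quad\text{and}\quad|\nabla_t\dot\gamma|_{T_\gamma W}<\Gamma\,Q(\dot\gamma)
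$$
for all regular $C^2$ curves $\gamma$ in $W$. Here $\Gamma$ is a large constant. The first and second derivatives of $f$ are then uniformly bounded. We measure subsets of $W$ by the volume $|\cdot|$ of their sets of directions, and write $\la g\ra_W$ for the average of $g$ on $W$. The next two lemmas are versions of the curvature and distortion bounds of \cite{BCST03}.

\begin{lemma}\label{le.front}
If $\Gamma$ is large, the image of a front $W$ is locally a front. The backward map $v(Ty)\mapsto v(y)$, $y\in W$, has bounded first and second derivatives, and its Jacobian is at least $\delta(y)^{1/2}/C$.
\end{lemma}

\begin{proof}
By (F3), $Q\ge2\kappa|\cdot|^2$ on the tangent planes of the image, which is therefore locally a graph. Let $\gamma_-$ be a curve in $W$ and $\gamma_+=T\gamma_-$, and write $\gamma_\pm=\pi_\pm(z)$. Then $|\dot z|\le C|\dot\gamma_+|$ and
$$
\nabla_t\dot\gamma_\pm=\xi_\pm+O(|\dot\gamma_+|^2),\qquad\xi_\pm=D\pi_\pm\,\ddot z .
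$$
Since $\xi_+=DT\xi_-$, \eqref{eq.lambda} and \eqref{eq.quot} give the curvature bound $\lambda^3\Gamma+C$ for the image, with $C$ independent of $\Gamma$. This is less than $\Gamma$ for large $\Gamma$.

If $v(\gamma_+)$ is a unit speed geodesic, then $\xi_+$ and $\dist(\xi_-,T_{\gamma_-}W)$ are bounded. As $Q(\xi_-)\le Q(\xi_+)$ and $Q$ is uniformly positive along $W$, the vector $\xi_-$ is bounded too. This bounds the second derivative of the backward map. Finally, by (F2), $DT$ expands $m$-volumes by at most $C/|\det D\pi_-|$.
\end{proof}

Let $W^{(k)}$ be the part of $W$ where $T^k$ is defined. It is open, and it has full measure by (F1) and (F3). Write $\delta_k=\delta\circ T^k$ and $v_k=v\circ T^k$. For a small constant $\eps_0$, set
$$
r_0=\eps_0\min\{1,\dist(v,\partial V)\},\qquad r_{k+1}=\min\{\lambda^{-1}r_k,\ \eps_0\delta_k\}.
$$
For $0<t<1$, this gives
\begin{equation}\label{eq.rk}
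r_k^{-t}\le\lambda^{kt}r_0^{-t}+C\sum_{j<k}\lambda^{(k-j)t}\delta_j^{-t}.
\end{equation}

\begin{lemma}\label{le.dist}
For $x\in W^{(k)}$, the local inverse of $v_k|_W$ at $x$ extends to the ball of radius $2r_k(x)$ about $v_k(x)$. On its image, $\delta_0,\dots,\delta_{k-1}$ and $r_0,\dots,r_k$ stay within a factor $2$ of their values at $x$. The density $\psi_k=|\det Dv_k|^{-1}$, as a function of $v_k$, satisfies $|\nabla\log\psi_k|\le Cr_k^{-1/2}$.
\end{lemma}

\begin{proof}
Lift a radius of the ball as far as possible. By \eqref{eq.lambda}, the $j$th image of the lift has length at most $C\lambda^{k-j}r_k(x)$. This is at most $C\eps_0\delta_j(x)$ for $j<k$, and at most $C\eps_0\dist(v(x),\partial V)$ for $j=0$. For small $\eps_0$ the lift stays in a compact part of $W^{(k)}$ where the stated comparisons hold, so it can be completed. By Lemma~\ref{le.front},
\[
|\nabla\log\psi_k|\le C\sum_{j<k}\lambda^{k-j}\delta_j^{-1/2}\le Cr_k^{-1/2}\sum_{j<k}\lambda^{(k-j)/2}.\qedhere
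\]
\end{proof}

A \emph{cell} of \emph{size} $\rho=2^{-i}$ is the radial projection to $\Sp$ of an open dyadic cube of generation $i$ in a face of $[-1,1]^d$. For each $x\in W^{(k)}$, lift through $x$ the cells that contain $v_k(x)$ and have diameter at most $r_k(x)$. Any two lifts are nested or disjoint. The maximal ones partition $W$ mod $0$, and we call them \emph{$k$-pieces}. If $Z$ is a $k$-piece, then $T^kZ$ is a front over a cell of size $\asymp r_k|_Z$, and $\psi_k$ varies on $Z$ by a bounded factor.

\begin{lemma}\label{le.crude}
For $0<t<1$ and $k\ge0$, every front satisfies $\int_W\delta_k^{-t}\le C_{k,t}\int_Wr_0^{-t}$.
\end{lemma}

\begin{proof}
On a front over a cell of size $\rho$, (F1) and (F3) give $|\{|u_j|<s\}|\le Cs\rho^{m-1}$ for $s\le\delta_*/2$. So the average of $\delta^{-t}$ is at most $C_t\rho^{-t}$. Applying this to the images of the $k$-pieces, we get $\int_W\delta_k^{-t}\le C_t\int_Wr_k^{-t}$. Now use \eqref{eq.rk} and induction.
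\end{proof}

The constant $C_{k,t}$ may grow exponentially with $k$. The next two subsections remove this growth.

\subsection{An inequality for convex bodies}
For compact convex sets $K,\cE\subset\R^m$, write
$$
\vol(K+t\cE)=\sum_{j=0}^mw_j(K,\cE)\,t^j .
$$
We use the following facts about these mixed volumes \cite{Sch14}. We have $w_0=\vol K$, and each $w_j$ is monotone in both arguments. If $B$ is the unit ball, then $w_j(K,B)=c_jV_{m-j}(K)$, where $c_j>0$ and $V_i$ is the $i$th intrinsic volume. The $V_i$ are valuations and do not depend on the ambient dimension. If $H$ is a linear hyperplane and $K_s$ are the sections of $K$ parallel to $H$, Fubini's theorem gives $w_m(K,B\cap H)=0$ and
\begin{equation}\label{eq.slices}
w_j(K,B\cap H)=c_j\int V_{m-1-j}(K_s)\,ds,\qquad j<m .
\end{equation}
For a large number $\Lambda$, define
$$
\Phi(K,\cE)=\sum_{j=1}^m\Lambda^j\,(\vol K)^{1-\frac1{2j}}\,w_j(K,\cE)^{\frac1{2j}},\qquad\Phi(\emptyset,\cE)=0 .
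$$
This function is monotone in both arguments and $\Phi(K,t\cE)=t^{1/2}\Phi(K,\cE)$. It scales like a volume when one linear map is applied to both arguments. Suppose that convex bodies $Z_i\subset K$ lie in non-overlapping slabs parallel to $H$. Then \eqref{eq.slices} and H\"older's inequality give
\begin{equation}\label{eq.super}
\sum_i\Phi(Z_i,B\cap H)\le\Phi(K,B\cap H).
\end{equation}
Replacing $B$ by $B\cap H$ amounts to an infinite stretch across $H$. The next lemma says that a cut costs almost nothing if one side receives such a stretch.

\begin{lemma}\label{le.convex}
Given $\eps>0$, the following holds for large $\Lambda$. If a hyperplane parallel to $H$ cuts a convex body $K$ into $K'$ and $K''$, then
$$
\Phi(K',B)+\Phi(K'',B\cap H)\le(1+\eps)\,\Phi(K,B).
$$
\end{lemma}

\begin{proof}
Write $w_j=w_j(K,B)$, $\Phi=\Phi(K,B)$ and $K_0=K'\cap K''$. We have
$$
w_j(K',B)+w_j(K'',B\cap H)\le w_j+e_j,\qquad e_j=\min\{w_j(K_0,B),\,w_j(K,B\cap H)\}.
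$$
The first bound in the minimum comes from the valuation property, and the second from monotonicity. Note that $e_m=0$.

Let $1\le j<m$, and let $L$ be the width of $K$ across $H$. The body $K$ contains a cone over $K_0$ of height at least $L/2$. So \eqref{eq.slices} yields
$$
L\,w_j(K_0,B)\le Cw_{j-1}(K,B\cap H)\le Cw_{j-1},\qquad w_j(K,B\cap H)\le CL\,w_{j+1}.
$$
Hence $e_j\le C(w_{j-1}w_{j+1})^{1/2}$, with $C$ depending only on $m$. By H\"older's inequality, the left side in the lemma is at most
$$
\sum_{j=1}^m\Lambda^jw_0^{1-\frac1{2j}}(w_j+e_j)^{\frac1{2j}}\le\Phi+C\sum_{j=1}^{m-1}\Lambda^jw_0\Big(\frac{w_{j-1}w_{j+1}}{w_0^2}\Big)^{\frac1{4j}} .
$$
The definition of $\Phi$ gives $(w_i/w_0)^{1/2}\le\Lambda^{-i^2}(\Phi/w_0)^i$ for $0\le i\le m$. Since $(j-1)^2+(j+1)^2=2j^2+2$, the $j$th term of the last sum is at most $\Lambda^{-1/j}\Phi$.
\end{proof}

We fix $\eps$ and $\Lambda$ so that $\theta_0=\lambda^{1/2}(1+\eps)^\ell<1$, with $\ell$ as in (F1).

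\subsection{Growth of fronts}
A \emph{blow-up} over a convex body $K\subset\R^m$ consists of parameters $\omega_n\to\omega_0$, numbers $\rho_n\to0$, and $C^1$ maps $\chi_n$ from the interior of $K$ into fronts in a fixed $\Sigma_i$. We require that, uniformly, $\chi_n$ tends to a point $y_0\in\overline{\Sigma_i}$ and $\rho_n^{-1}D\chi_n$ tends to an injective linear map $A$. The \emph{ellipsoid} of the blow-up is $\cE=\{z:Q_{y_0}(Az)\le1\}$. In the next statement, $\delta_k$ refers to $T_{\omega_n}$.

\begin{proposition}\label{pr.blow}
There is $C_*$ such that, for every $k\ge0$ and every blow-up,
$$
\limsup_{n\to\infty}\int_K\Big(\frac{\rho_n}{\delta_k\circ\chi_n}\Big)^{1/2}dz\le C_*\theta_0^k\,\Phi(K,\cE).
$$
\end{proposition}

\begin{proof}
After a linear change of variables, $\cE=B$. We pass freely to subsequences of one that realizes the upper limit. The maps $\rho_n^{-1}v\circ\chi_n$ are uniformly bi-Lipschitz for large $n$. So the image of $\chi_n$ is a front on which $r_0\ge\text{const}\cdot\rho_n\dist(z,\partial K)$. By Lemma~\ref{le.crude} with $t=3/4$, the integrands are bounded in $L^{3/2}(K)$. Subsets of $K$ of small volume may therefore be neglected.

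If $u_j$ vanishes at $(\omega_0,y_0)$, the derivative of $\rho_n^{-1}u_j\circ\chi_n$ tends to a linear form of norm at least $1/C$. Let $H_j$ be its kernel. We may assume that $\rho_n^{-1}u_j\circ\chi_n$ tends uniformly to a limit $\hat u_j$, which is an affine function or $\pm\infty$.

Let $k=0$. The set $K\cap\{|\hat u_j|<s\}$ has volume at most $\min\{w_0,Csw_1\}$, because $w_1=w_1(K,B)$ is the surface area of $K$. Thus $\int_K|\hat u_j|^{-1/2}\le C(w_0w_1)^{1/2}\le C\Phi(K,B)$. By (F1), this proves the case $k=0$ and determines $C_*$.

Assume the result for $k-1$, and apply (F4) at $(\omega_0,y_0)$. In the limit, $R_0,R_1,\dots,R_l$ correspond to convex subsets $K_0,K_1,\dots,K_l$ of $K$. They are obtained by cutting off $K_1,\dots,K_l$ in turn, along hyperplanes parallel to $H_1,\dots,H_l$. Some of them may be empty. Lemma~\ref{le.convex} gives
\begin{equation}\label{eq.cuts}
\Phi(K_0,B)+\sum_{j=1}^l\Phi(K_j,B\cap H_j)\le(1+\eps)^\ell\,\Phi(K,B).
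\end{equation}
It suffices to show that each $K_j$ contributes at most $C_*\theta_0^{k-1}\lambda^{1/2}$ times its term in \eqref{eq.cuts}.

Over any convex body in the interior of $K_0$, the maps $T\chi_n=\Psi_0\chi_n$ form a blow-up. Its ellipsoid lies in $\lambda B$, by \eqref{eq.lambda}. The induction hypothesis gives the claim for $K_0$.

Now fix $j\ge1$ and drop the index from $u_j,H_j,\Psi_j,G_j$. Choose orthonormal coordinates $z=(z_1,z')$ with $H=\{z_1=0\}$, and let $B'$ be the unit ball of $\R^{m-1}$. Up to small volume, $K_j$ is a finite union of cylinders $Z=I\times K'$ in its interior, with non-overlapping intervals $I$ and convex bases $K'$. After a change of variables that tends to the identity in $C^1$, and a choice of sign for $z_1$, we have on these cylinders
$$
-u\circ\chi_n=\alpha_n+\beta\rho_nz_1\ge\text{const}\cdot\rho_n,\qquad\alpha_n\to0,\quad\beta>0 .
$$
For $t\in I$, set $s=(\alpha_n+\beta\rho_nt)^{1/2}$. Then $s\to0$ and $\rho_n/s\to0$, uniformly in $t$. Fix a large $L$. Divide $I$ into consecutive intervals $[t,t+2Ls/\beta]$ and a remainder whose length tends to zero. For each $n$, choose the resulting slab of $Z$ on which the integrand has the largest average. On $[0,L]\times K'$, define
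$$
\tilde\chi_n(z_1,z')=T\chi_n(t+2sz_1/\beta,z')=\Psi\Big(\sqrt{s^2+2\rho_nsz_1},\ G\chi_n(t+2sz_1/\beta,z')\Big).
$$
Then $\rho_n^{-1}D\tilde\chi_n$ tends uniformly to
$$
\tilde A(z_1,z')=z_1\,\partial_1\Psi+D_2\Psi\,DG\,A(0,z'),
$$
which does not depend on $L$. Passing to the limit in \eqref{eq.lambda} gives $Q(\tilde A(z_1,z'))\ge\lambda^{-2}|z'|^2$. As $\partial_1\Psi\ne0$, the map $\tilde A$ is injective, and its range is an unstable plane. So $(\tilde\chi_n)$ is a blow-up with ellipsoid inside $\cE'=[-R,R]\times\lambda B'$, for some $R$ independent of $L$. By induction, $Z$ contributes at most
$$
C_*\theta_0^{k-1}\,\frac{|I|}L\,\Phi([0,L]\times K',\cE').
$$
Since $\vol([0,L]\times K'+t\cE')=(L+2Rt)\vol(K'+t\lambda B')$, this tends to $C_*\theta_0^{k-1}\lambda^{1/2}\Phi(Z,B\cap H)$ as $L\to\infty$. Summing over the cylinders with \eqref{eq.super} proves the claim for $K_j$.
\end{proof}

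The following estimate is our form of condition (H4).

\begin{theorem}\label{th.growth}
There is $\theta<1$ such that, for every $T$ in the family, every front $W$ and all $n\ge0$,
$$
\int_W\big(\delta_n^{-1/2}+r_n^{-1/2}\big)\le C\Big(\theta^n\int_Wr_0^{-1/2}+|W|\Big).
$$
\end{theorem}

\begin{proof}
Take any sequence of maps and of fronts over cells of sizes tending to zero, and parametrize the cells by the unit cube. By compactness and the $C^2$ bound, a subsequence is, up to translations, a blow-up with ellipsoid in $CB$. Hence Proposition~\ref{pr.blow} for small cells, and Lemma~\ref{le.crude} for the others, give
$$
\la\delta_k^{-1/2}\ra_{W'}\le C\theta_0^k\rho^{-1/2}+C_k
$$
for all fronts $W'$ over a cell of size $\rho$. Here $C$ does not depend on $k$.

Set $I_n=\int_W\delta_n^{-1/2}$ and $X=\int_Wr_0^{-1/2}$. Applying the last bound to the images of the $n$-pieces and using \eqref{eq.rk}, we get
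$$
I_{n+k}\le C\theta_0^k\Big(\lambda^{n/2}X+\sum_{j<n}\lambda^{(n-j)/2}I_j\Big)+C_k|W| .
$$
Fix $\theta\in(\theta_0,1)$, and then $k$ with $(\theta_0/\theta)^k$ small. For large $A$, the bound $I_n\le A(\theta^nX+|W|)$ holds for $n<k$ by Lemma~\ref{le.crude}. The last inequality propagates it to all $n$. The bound for $r_n$ follows from \eqref{eq.rk}.
\end{proof}

\subsection{Lasota--Yorke inequalities}
The seminorms below follow the pattern of \cite{GL06,DZ13}, with dyadic cells as test objects in the spirit of \cite{AS19}. For a bounded Borel function $g$ on $\Sigma$, set
$$
a(g)=\sup\rho^{1/4}|\la g\ra_W|,\qquad b(g)=\sup\rho^{1/2}\frac{|\la g\ra_W-\la g\ra_{W'}|}{\|f-f'\|_\infty^{1/16}},\qquad\|g\|=a(g)+b(g).
$$
Here $W\neq W'$ are fronts in the same $\Sigma_i$, with sections $f,f'$ over the same cell of size $\rho$. Let $Ug=g\circ T$, extended by zero where $\delta=0$.

A \emph{weight} of norm at most $L$ is a $C^1$ function $h$ on $\{\delta>0\}$ such that
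$$
|h|\le L\quad\text{and}\quad|Dh\,\xi|\le L(|\xi|+|DT\xi|).
$$
In this subsection $N\ge1$ and $h$ is a weight of norm at most $1$.

We first record an elementary bound. Let $S$ be a cell of size $\rho$ and $t\in\{1/4,1/2\}$. Suppose that a bounded function $g$ has averages of modulus at most $A\tilde\rho^{-t}$ on all subcells of each size $\tilde\rho$. If $|\psi|\le\alpha\le1$ and $\operatorname{Lip}\psi\le1/\rho$, then
\begin{equation}\label{eq.test}
\Big|\int_S\psi g\Big|\le CA\rho^{-t}|S|\sum_{i\ge0}2^{it}\min\{\alpha,2^{-i}\}\le CA\alpha^{1-t}\rho^{-t}|S| .
\end{equation}
To see this, expand $\psi$ in dyadic martingale differences. The $i$th one is constant on cells of size $2^{-i}\rho$ and bounded by $C\min\{\alpha,2^{-i}\}$.

On an $N$-piece, $h$ is a uniformly Lipschitz function of $v_N$. So Lemma~\ref{le.dist} and \eqref{eq.test}, summed over the pieces, give for every front
\begin{equation}\label{eq.weak}
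\Big|\int_Wh\,U^Ng\Big|\le Ca(g)\int_Wr_N^{-1/4}.
\end{equation}
If $W$ lies over a cell of size $\rho$, Theorem~\ref{th.growth} and the Cauchy--Schwarz inequality turn this into
\begin{equation}\label{eq.LYa}
\rho^{1/4}|\la h\,U^Ng\ra_W|\le C(\theta^{N/2}+\rho^{1/4})\,a(g).
\end{equation}
To estimate $b$ we need two lemmas. In the first, primes refer to a second map $T'$ of the family and a second front, and $h=1$ if $T'\ne T$.

\begin{lemma}\label{le.compare}
Let $W,W'$ be fronts over a cell $S$ of size $\rho$. Let $W_g$ be a union of $N$-pieces with $|W\setminus W_g|\le\alpha\rho^{-1/2}|S|$. Suppose that $x\mapsto x'$ is a continuous injection of $W_g$ into $W'^{(N)}$, that $T^Nx$ and $T'^Nx'$ lie in the same fibre at distance at most $\beta$, and that
$$
r_N'(x')\asymp r_N(x),\qquad|\psi_N'(x')/\psi_N(x)-1|\le\alpha,\qquad|h(x)-h(x')|\le\alpha .
$$
Then $\rho^{1/2}|\la h\,U^Ng\ra_W-\la h\,U'^Ng\ra_{W'}|\le C\big(\beta^{1/16}b(g)+\alpha^{1/2}a(g)\big)$.
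\end{lemma}

\begin{proof}
By \eqref{eq.LYa}, we may assume that $\alpha$ is small. A piece $Z\subset W_g$ and its image $Z'$ are mapped to fronts over a common cell, with sections $f_N,f_N'$. Put $\psi=h\psi_N$ and $\psi'=h\psi_N'$, as functions on this cell. The difference of the integrals over $Z$ and $Z'$ is
$$
\int\psi\,(g\circ f_N-g\circ f_N')+\int(\psi-\psi')\,g\circ f_N' .
$$
By \eqref{eq.test}, its modulus is at most $C(\beta^{1/16}b(g)+\alpha^{3/4}a(g))\int_Zr_N^{-1/2}$. Sum over $Z$ and use $\int_Wr_N^{-1/2}\le C\rho^{-1/2}|S|$.

The unmatched part $X$ of $W'$ has measure at most $2\alpha\rho^{-1/2}|S|$. If an $N$-piece of $W'$ meets some $Z'$, the two are nested and have comparable sizes. So, after subdividing the pieces of $W'$ a bounded number of times, $X$ is a union of them mod $0$. As in \eqref{eq.weak}, it contributes at most
$$
Ca(g)\int_X(r_N')^{-1/4}\le Ca(g)|X|^{1/2}\Big(\int_{W'}(r_N')^{-1/2}\Big)^{1/2}\le Ca(g)\alpha^{1/2}\rho^{-1/2}|S| .
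$$
The same bound holds for $W\setminus W_g$.
\end{proof}

\begin{lemma}\label{le.shadow}
There are $C_1,\eps_1>0$ with the following property. Let $W,W'\subset\Sigma_i$ be fronts with sections $f,f'$, let $x\in W^{(N)}$ and $\eps\le\eps_1$. Assume that $|f-f'|\le\eps$ and $\|Df-Df'\|\le\eps_1$ on the ball of radius $C_1\eps$ about $v(x)$, and that $\delta_k(x)\ge C_1\lambda^k\eps$ for $k<N$.

Then a path with constant $v_N$ joins $x$ to a point $x'\in W'$. Its $k$th image has length at most $C\lambda^k\eps$ for $k\le N$, and along it $\delta_k$ stays within a factor $2$ of $\delta_k(x)$ for $k<N$. The map $x\mapsto x'$ is continuous and injective.
\end{lemma}

\begin{proof}
Over the ball, the graphs $W_t$ of $(1-t)f+tf'$ lie in $\Sigma_i$. For small $\eps_1$, we have $Q\ge\frac\kappa2|\cdot|^2$ on their tangent planes, so $v_N|_{W_t}$ is a local diffeomorphism where defined. The conditions $x^t\in W_t$ and $v_N(x^t)=v_N(x)$ therefore determine a unique maximal path with $x^0=x$.

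Let $\xi_k$ be the velocity of $T^kx^t$. Since $\xi_N$ is vertical, (F3) gives $Q(\xi_k)\le-2\kappa|\xi_k|^2$ for $k\le N$. Then \eqref{eq.lambda} gives $|\xi_k|\le C\lambda^k|\xi_0|$. The vector $\xi_0$ is within $\eps$ of the tangent plane of $W_t$ and $Q(\xi_0)\le0$, so $|\xi_0|\le C\eps$. For large $C_1$, the path thus stays away from the singularities and from the boundary of the ball, and it extends to $t=1$. Continuity and injectivity follow from the implicit function theorem and the uniqueness of the path.
\end{proof}

\begin{proposition}\label{pr.LY}
We have $a(h\,U^Ng)\le Ca(g)$ and $b(h\,U^Ng)\le C\lambda^{N/16}b(g)+Ca(g)$.
\end{proposition}

\begin{proof}
The first bound follows from \eqref{eq.LYa}. For the second, let $W,W'$ lie over a cell $S$ of size $\rho$, and set $\eps=\|f-f'\|_\infty$. By the first bound, we may assume that $\eps$ is small. Put $\eta_k=\lambda^k\eps$. Let $W_g$ be the union of the $N$-pieces that contain a point with $r_k\ge\eta_k^{1/4}$ for all $k\le N$. By Theorem~\ref{th.growth},
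$$
|W\setminus W_g|\le\sum_k\eta_k^{1/8}\int_Wr_k^{-1/2}\le C\eps^{1/8}\rho^{-1/2}|S| .
$$
On $W_g$ we have $\delta_k\ge\eta_k^{1/4}/C$ for $k<N$, and $\dist(v,\partial S)\ge\eps^{1/4}/2$. Interpolation between the $C^0$ and $C^2$ bounds gives $\|Df-Df'\|\le C\eps^{1/2}$ at distance more than $\eps^{1/2}$ from $\partial S$. So Lemma~\ref{le.shadow} defines $x\mapsto x'$ on $W_g$, with $r_N'(x')\asymp r_N(x)$ and $|h(x)-h(x')|\le C\eps$.

It remains to compare the densities. Identify nearby tangent spaces by orthogonal projection. By \eqref{eq.H1}, the derivatives of $T$ at $T^kx$ and $T^kx'$ have norm at most $C\eta_k^{-1/8}$ and differ by at most $C\eta_k^{5/8}$. Let $P_k,P_k'$ be the tangent planes of the two images at these points. Take a unit vector $e_k\in P_k'$, with preimages $e_j\in P_j'$. Then $|e_j|\le C\lambda^{k-j}$ and, by \eqref{eq.quot},
$$
|e_0|_{P_0}\le C\eps^{1/2}|e_0|,\qquad|e_{j+1}|_{P_{j+1}}\le\lambda|e_j|_{P_j}+C\eta_j^{1/2}|e_j| .
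$$
Hence the angle between $P_k$ and $P_k'$ is at most $C\sum_{j\le k}\lambda^{2(k-j)}\eta_j^{1/2}\le C\eta_k^{1/2}$. So the derivatives of $v_k\mapsto v_{k+1}$ along the two fronts differ by at most $C\eta_k^{3/8}$. Their inverses are bounded, and therefore $\psi_N'/\psi_N=\prod_k(1+O(\eta_k^{3/8}))=1+O(\eps^{3/8})$. Apply Lemma~\ref{le.compare} with $\alpha=C\eps^{1/8}$ and $\beta=C\lambda^N\eps$.
\end{proof}

In particular, $\|U^ng\|\le C\|g\|$ for all $n$. Taking $g=1$ gives $\|h\|\le C$.

\subsection{Convergence to a steady state}
Let $\mathcal B$ be the space of periodic bounded Borel functions with $\|g\|<\infty$. The next result adapts the perturbation scheme of Keller and Liverani \cite{KL99}.

\begin{theorem}\label{th.gap}
Suppose that $T_0=T_{\omega_0}$ has a weakly mixing invariant probability measure $\mu_0$ on $\Sigma/\Z^d$, and that $(T_0)_*\mathrm{Leb}\ll\mu_0$. Then there is $\vartheta<1$ such that every $T_\omega$ with $\omega$ near $\omega_0$ admits a linear functional $\mu$ on $\mathcal B$ with
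$$
\|U^ng-\mu(g)\|\le C\vartheta^n\|g\|,\quad\text{for all $g\in\mathcal B$ and $n\ge0$.}
$$
\end{theorem}

\begin{proof}
Given $\alpha>0$, there are $N$ and finitely many fronts $W_i$ over cells such that
\begin{equation}\label{eq.finite}
\|U^{n+N}g\|\le\alpha\|g\|+C\max_i|\la U^ng\ra_{W_i}|
\end{equation}
for all $\omega$, $n\ge N$ and $g\in\mathcal B$, with $C$ independent of $\alpha$. Indeed, Proposition~\ref{pr.LY} bounds the left side by $C\lambda^{N/16}\|g\|+Ca(U^ng)$. Small cells contribute little to $a(U^ng)$, by \eqref{eq.LYa}. The fronts over the finitely many other cells form, modulo $\Z^d$, a totally bounded set for the uniform distance. Since $b(U^ng)\le C\|g\|$, they can be replaced by a finite net.

Next let $W$ be a front over a cell. We claim that
\begin{equation}\label{eq.wm}
\la U_0^ng\ra_W\to\mu_0(g)\quad\text{along a set of integers of density one.}
\end{equation}
As $g$ is bounded, it suffices to treat the restriction of $W$ to a relatively compact subcell. Adding to its section the projection of a small vector $z\in\R^d$ onto $v^\perp$ gives another front. Averaging over $|z|<s$ produces an absolutely continuous measure, for which the claim holds by weak mixing. The error is $O(s^{1/16})$ uniformly in $n$, because $b(U_0^ng)$ is bounded. This proves \eqref{eq.wm}. It also gives $|\mu_0(g)|\le C\|g\|$.

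By \eqref{eq.finite}, \eqref{eq.wm} and the boundedness of the powers of $U_0$, we have $\|U_0^ng-\mu_0(g)\|\to0$ for each $g$. The convergence is uniform on the unit ball of $\mathcal B$. Indeed, the vectors $(\la U_0^Ng\ra_{W_i})_i$ form a bounded set in a finite dimensional space. So, by \eqref{eq.finite}, the ball has a finite subset containing, for each $g$ in the ball, some $\tilde g$ with $\|U_0^n(g-\tilde g)\|\le C\alpha$ for all $n\ge2N$. Then also $|\mu_0(g-\tilde g)|\le C\alpha$.

Now fix a small $\alpha$, and $n\ge N$ such that $|\la U_0^ng\ra_{W_i}-\mu_0(g)|\le\alpha\|g\|$ for all $i$ and $g$. Choose finitely many $n$-pieces of $W_i$ for $T_0$ that fill all but an arbitrarily small part of it. Near their closures, $T_\omega^n\to T_0^n$ in $C^1$ as $\omega\to\omega_0$, and $\delta_0,\dots,\delta_{n-1}$ converge uniformly. The inverse function theorem gives nearby disjoint lifts of the same cells for $T_\omega$. By Lemma~\ref{le.compare}, for $\omega$ near $\omega_0$,
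$$
|\la U^ng\ra_{W_i}-\la U_0^ng\ra_{W_i}|\le\alpha\|g\| .
$$
Applying \eqref{eq.finite} to $g-\mu_0(g)$, we get $\|U^{n+N}g-\mu_0(g)\|\le C\alpha\|g\|\le\frac12\|g\|$. Since $U$ fixes constants, iterating this inequality proves the theorem.
\end{proof}

\section{Driven Lorentz gases}

Let $\Omega$ be the closure, in the $C^3$ topology, of the set of pairs $\omega=(F,\varphi)$ that are $\eps$-close to $\omega_0=(0,\id)$ in $C^4$. It is compact. The number $\eps$ is chosen small after the other geometric constants. A \emph{free trajectory} is a solution of \eqref{eq.force} that ignores the scatterers.

\subsection{Poincar\'e return map}
Let $3\tau_0$ be the least distance between scatterers. Let $\Sigma_O$ be the set of oriented lines that meet the open $\tau_0/2$-neighbourhood of $O$. With an origin chosen periodically in $O$, this is a bounded open subset of $\mathcal L$ with convex fibres. We identify such a line with the phase point at which it leaves the $\tau_0$-neighbourhood of $O$, which it does transversally. Thus $\Sigma=\bigsqcup_O\Sigma_O$ is a cross-section that does not depend on $\omega$.

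For $y\in\Sigma_O$, follow the trajectory through its first collision, with $O'$ say, until it reaches $\Sigma_{O'}$. This defines $Ty$ and the return time $\tau(y)$. By finite horizon, $\tau\asymp1$ for small $\eps$. Let $\Pi:M\to\Sigma$ be the flight from $M_O$ to $\Sigma_O$. If $\cT$ is the collision map on $M$, then $T\Pi=\Pi\cT$. For $q\in\partial O$, let $W_q$ be the image under $\Pi$ of the set of states in $M_O$ with position $q$.

\begin{proposition}\label{pr.verify}
For small $\eps$, the maps $T$ satisfy (F1)--(F4), and each $W_q$ is a front.
\end{proposition}

\begin{proof}
\emph{Condition} (F1). Consider the boundedly many scatterers $O'\ne O$ within reach of one flight from $\Sigma_O$. For a large fixed $L$, let $u_{O'}(y)$ be the minimum over $0\le t\le L$ of the signed distance from the free trajectory of $y$ to $\partial O'$, taken negative inside $O'$. This function is Lipschitz. If $|u_{O'}|<\delta_*$ and $\delta_*$ is small, strict convexity shows that the minimum is attained at a unique nondegenerate interior time $t_*$. So $u_{O'}$ is uniformly $C^3$ there.

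Let $\delta(y)$ be the minimum of $\delta_*$ and of $|u_{O'}(y)|$, over those $O'$ that the trajectory approaches within $\delta_*$ up to and including its first contact with a scatterer. It vanishes exactly when that contact is tangential. Near such a point, $\delta\le|u_{O'}|$ for the scatterer touched. Near any other point, $\delta$ is the minimum of a fixed family of Lipschitz functions. This gives (F1).

\emph{Conditions} (F2) \emph{and} (F4). Let $z=(q,v)$ be an incoming state on $\partial O'$, with $c=-\la v,n\ra\ge0$ and reflected velocity $v^+=v+2cn$. Let $\pi_-(z)$ be the backward free flight to $\Sigma_O$, and set $\pi_+(z)=\Pi\varphi(q,v^+)$. Both maps are uniformly $C^3$ up to $c=0$, and $\pi_-$ extends across $c=0$. The flux through $\partial O'$ has density $c$, so $|\det D\pi_-|\asymp c$.

Let $\mathcal K$ be the second fundamental form. For $\omega=\omega_0$, the map $D\pi_-$ has a kernel only if $c=0$, and it is spanned by the variation $(q',v')=(v,0)$. This variation changes $v^+$ by $-2\la\mathcal Kv,v\ra n\ne0$. So $(\pi_-,\pi_+)$ is an immersion, and by compactness it is a uniform one for small $\eps$. In other words,
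\begin{equation}\label{eq.imm}
|z'|\le C(|\xi|+|DT\xi|),\qquad\xi=D\pi_-\,z' .
\end{equation}
Along the free trajectory of $z$, the signed distance to $\partial O'$ has initial derivative $-c$. Its second derivative is uniformly positive when $c$ is small. Hence $-u_{O'}\circ\pi_-=w^2$ near $c=0$, where $w$ is $c$ times a positive $C^1$ function. In particular,
\begin{equation}\label{eq.depth}
\min\{\delta_*,|u_{O'}|\}\asymp c^2
\end{equation}
for the scatterer that is hit. This completes (F2).

Near a tangency, complete $u_{O'}$ to local coordinates $(u_{O'},G)$. The kernel of $D\pi_-$ is the flow direction, along which $c$ has nonzero derivative. So $(w,G\circ\pi_-)$ is a $C^1$ chart. Let $\Psi$ be $\pi_+$ in this chart. Then $T=\Psi(|u_{O'}|^{1/2},G)$, and $\partial_1\Psi\ne0$ by the immersion property.

Given a parameter and a point $y_0$, list in order the scatterers that the free trajectory touches before it first enters one. They give $u_1,\dots,u_l$ and $\Psi_1,\dots,\Psi_l$. The scatterer that is entered is hit transversally and gives $\Psi_0$. All these maps depend continuously on $\omega$ in $C^1$, so (F4) holds.

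\emph{Condition} (F3). We use the classical form of \cite{SC87,W00}, with a correction that makes it strictly monotone. By finite horizon, there is a smooth periodic function $\chi\ge0$, supported inside the scatterers, whose integral on every sufficiently long segment is at least $1$. The function
$$
\Theta(q,v)=\int_0^\infty\exp\Big(-\int_0^t\chi(q+sv)\,ds\Big)dt
$$
is smooth, positive and periodic, and $\la v,\nabla_q\Theta\ra=-1$ outside the scatterers. Represent a variation $(q',v')$, modulo the flow direction, by
$$
\eta=q'-\la q',v\ra v,\qquad\zeta=v'-\la q',v\ra F .
$$
For small $\beta>0$, set $\cQ=\la\eta,\zeta\ra-\beta\Theta|\eta|^2$. If $F=0$, then $\dot\eta=\zeta$ and $\dot\zeta=0$, so outside the scatterers
$$
\dot\cQ=|\zeta|^2+\beta|\eta|^2-2\beta\Theta\la\eta,\zeta\ra .
$$
This form is positive definite for small $\beta$, and it remains so for small $\eps$.

At a specular reflection, take $q'$ tangent to the scatterer. Then $\la q',v\ra=\la q',v^+\ra$, so $|\eta|$ is unchanged. The jump of $\la\eta,\zeta\ra=\la q',\zeta\ra$ equals
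$$
2c\la\mathcal Kq',q'\ra-\la q',v\ra\,\la q',F(q,v^+)-F(q,v)\ra .
$$
The last term is $O(\eps c|q'|^2)$, and the jump of $\Theta$ is $O(c)$. So $\cQ$ does not decrease, if $\beta$ and $\eps$ are small.

The flights before and after the collision each last at least $\tau_0$. Together they increase $\cQ$ by a fixed multiple of $|\xi|^2+|DT\xi|^2$. By \eqref{eq.imm}, the impulse changes $\cQ$ by at most $C\eps(|\xi|^2+|DT\xi|^2)$. Let $Q$ be the restriction to $\Sigma$ of the form $\cQ$ for $F=0$. Replacing $\cQ$ by $Q$ causes an error of the same order. This proves the monotonicity in (F3), with $\kappa$ independent of small $\eps$. On vertical vectors, $Q=-\beta\Theta|\eta|^2$.

On an unstable plane, $\la\eta,\zeta\ra\ge|\xi|^2/C$ at time $0$. This persists along the free trajectory up to time $L$, because $\la\eta,\zeta\ra$ is nondecreasing when $F=0$. So $\xi\mapsto\eta(t_*)$ maps the plane onto $v^\perp$ with bounded inverse. We have $Du_{O'}\,\xi=\la e,\eta(t_*)\ra$, where $e\perp v$ is the unit gradient of the signed distance. This gives the transversality in (F3).

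Finally, along $W_q$ we have $\cQ=0$ at the initial point $q$, so $Q$ is uniformly positive on $W_q$. The map $v\mapsto v(\Pi(q,v))$ is $C^2$-close to the identity of the closed hemisphere. So $W_q$ is a front, once $\kappa$ is small and $\Gamma$ is large.
\end{proof}

By \eqref{eq.imm}, a function that is uniformly $C^1$ in the collision state $z$ on each branch is a weight. This applies to the displacement $q(Ty)-q(y)$, to $\tau$, and more generally to
$$
\hat\phi(y)=\int_0^{\tau(y)}\phi(Y_ty)\,dt,\qquad\phi\in C^1 .
$$
Their norms are bounded uniformly in $\omega$.

\subsection{The unperturbed map}
In this subsection $\omega=\omega_0$. We identify $M$ with $\Pi(M)$, so that $T$ maps $\Sigma$ into $M$ and restricts to the billiard map. This map preserves $\mu_0$, and $T^{-1}=\iota T\iota$ for $\iota(q,v)=(q,2\la v,n\ra n-v)$.

We need weak mixing for Theorem~\ref{th.gap}, and slightly more for the positivity of $\mathbf D$. The proof is a Hopf argument organized as in \cite{SC87}. The use of growth estimates in place of regularity of the singular set is due to \cite{BBT08}.

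\begin{proposition}\label{pr.eigen}
Let $g\neq0$ be locally square integrable on $\overline M$ with respect to $\mu_0$. Suppose that $g\circ T=\zeta g$ with $|\zeta|=1$, and that $g(x+z)=e^{i\la\mathbf k,z\ra}g(x)$ for some $\mathbf k\in\R^d$ and all $z\in\Z^d$. Then $g$ is constant almost everywhere.
\end{proposition}

\begin{proof}
Let $x_*\in M$ have no tangency in its past. We first find a neighbourhood of $x_*$, independent of $g$, on which $g$ is almost everywhere constant.

By the ergodic theorem and density, we may assume for this that $g$ is the pointwise limit of $\frac1n\sum_{j<n}\zeta^{-j}U^jg_0$. Here $g_0$ is smooth on $\overline\Sigma$ and has the same quasi-periodicity. Call a front \emph{typical} if the limit exists almost everywhere on it. Proposition~\ref{pr.LY} does not require periodicity. So, for typical fronts over a cell of size $\rho$,
\begin{equation}\label{eq.typ}
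|\la g\ra_W-\la g\ra_{W'}|\le C\|g_0\|\,\rho^{-1/2}\|f-f'\|_\infty^{1/16}.
\end{equation}

\emph{Step 1.} For small $R>0$ and a large constant $C_2$, let
$$
A_R=\{x\in M:\delta(T^{-j}x)\ge C_2\lambda^jR\ \text{ for all }j\ge1\}.
$$
Let $x\in A_R$, and let $q$ be the position of $T^{-n}x$. By \eqref{eq.depth}, the front $W_q$ has $r_n\ge2R$ at $T^{-n}x$. So $T^nW_q$ contains a front $W_n(x)$ through $x$, over the ball of radius $R$ about $v(x)$. For almost every $x$, all these fronts are typical.

The measure $\mu_0$ is the integral over $q$ of the images under $T^n$ of the measures $\la v,n(q)\ra dv$ on $W_q$. Their densities vary by a bounded factor on each $W_n(x)$. Hence Fubini's theorem gives
$$
\int_{A_R}\la H\ra_{W_n(x)}\,d\mu_0(x)\le C\int H\,d\mu_0
$$
for periodic $H\ge0$. Take $H=|g-g_1|\circ T^{-n}$, with $g_1$ a quasi-periodic Lipschitz approximation of $g$. On $W_n(x)$ we have $|g-g(x)|\le H+H(x)+C\lambda^n\operatorname{Lip}g_1$. It follows that, along a subsequence,
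\begin{equation}\label{eq.const}
\la|g-g(x)|\ra_{W_n(x)}\to0\quad\text{for almost every $x\in A_R$.}
\end{equation}

\emph{Step 2.} Fix a small $\alpha>0$. Let $B$ be a ball of radius $\alpha R$ near $x_*$. Reversing a flight preserves its distances to the other scatterers. So \eqref{eq.depth} gives
$$
\delta(T^{-j}x)\ge C^{-1}\min\{\delta_{j-1}(\iota x),\delta_{j-2}(\iota x)\},\qquad j\ge2 .
$$
Enclose $\iota B$ in a product of balls in $q$ and $v$ of comparable radius, and apply Theorem~\ref{th.growth} for each $q$. The proportion of $B$ that violates the $j$th condition in $A_R$ is then at most $C(x_*)(\lambda^j/\alpha)^{1/2}$. Any finite number of the conditions hold on all of $B$, if $B$ is close to $x_*$ and $R$ is small. Thus $A_R$ fills nine tenths of each small ball $B$ in a neighbourhood of $x_*$.

By \eqref{eq.lambda} and \eqref{eq.quot}, the images under $DT^j$ of the unstable planes at $T^{-j}x_*$ are $C\lambda^{2j}$-close to one another. Shrinking the neighbourhood, we may therefore assume that the tangent planes of all fronts $W_n(x)$, for $x\in B\cap A_R$ and large $n$, are $\alpha$-close to one another.

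\emph{Step 3.} Take $x,y\in B\cap A_R$ with typical fronts satisfying \eqref{eq.const}. Restrict $W=W_n(x)$ and $W'=W_n(y)$ to the ball of radius $R/2$ about $v(x)$. Their sections differ by at most $C\alpha R$, and their derivatives by at most $C\alpha$.

By Theorem~\ref{th.growth}, $\la\delta_j^{-1/2}\ra_W\le CR^{-1/2}$ for all $j$, and $\la r_k^{-1/2}\ra_W\le C$ for $k$ large in terms of $R$. Markov's inequality gives a constant $c_0>0$, independent of $\alpha,R,k,n$, and a set of positive measure over the ball of radius $R/4$ on which
$$
r_k\ge c_0\quad\text{and}\quad\delta_j\ge c_0\lambda^jR\ \text{ for all }j .
$$
Let $Z$ be a $k$-piece meeting this set. If $\alpha$ was chosen small, Lemma~\ref{le.shadow} applies on $Z$ and maps it to a set $Z'\subset W'$. The fronts $T^kZ$ and $T^kZ'$ lie over a cell of size at least $c_0/C$ and are $C\lambda^k$-close.

The densities $\psi_k$ on $Z$ and $Z'$ are bounded below independently of $n$. So, by \eqref{eq.const}, the averages of $g$ on $T^kZ$ and $T^kZ'$ tend to $\zeta^kg(x)$ and $\zeta^kg(y)$. Now \eqref{eq.typ} gives $|g(x)-g(y)|\le C\|g_0\|\lambda^{k/16}$ for all large $k$. Hence $g(x)=g(y)$.

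Thus $g$ takes one value on nine tenths of each small ball near $x_*$. This value is locally constant in the centre and the radius. By Lebesgue's density theorem, $g$ is almost everywhere constant near $x_*$.

\emph{Step 4.} Return to general $g$. Using $g\circ\iota$, we get the same conclusion near points with no tangency in the future. Consider one of the remaining points. Its last past tangency and its first future tangency are given by two smooth equations, whose differentials are $\la n,\eta\ra$ at the two points of tangency. A nonzero variation with $\eta=0$ at the first point has $\cQ>0$, hence $\eta\ne0$, at the second. So these variations realize every value of $\eta$ at the second point, and the two differentials are independent.

The remaining points therefore lie in countably many submanifolds of codimension two. Such a set cannot disconnect $M_O$, so $g$ equals a constant $g_O$ on each $M_O$. We have $g_{O'}=\zeta g_O$ whenever a flight without tangencies goes from $O$ to $O'$.

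By the same transversality, any scatterer $O_2$ has a tangent line that is tangent to no other scatterer. Perturbing it gives flights $O_1\to O_2$, $O_2\to O_3$ and $O_1\to O_3$. So $g_{O_2}=\zeta g_{O_2}$, and $\zeta=1$.

Finally, take a ray that starts outside the scatterers, and list those it meets up to the first one it enters. Consecutive ones are joined by flights without tangencies, so they carry the same constant. Every nearby ray meets one of them first. The constant is thus a locally constant function on the connected space of rays.
\end{proof}

Taking $\mathbf k=0$ shows that $\mu_0$ is weakly mixing. So Theorem~\ref{th.gap} applies to all $\omega$ near $\omega_0$, and we consider only such $\omega$ from now on.

\subsection{Physical measures}

\begin{proposition}\label{pr.measure}
On periodic weights, the functional $\mu$ is integration against a $T$-invariant probability measure, also denoted by $\mu$. If $g,h$ are periodic weights of norm at most $1$, then
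$$
\Big|\int h\cdot g\circ T^n\,d\mu-\mu(h)\mu(g)\Big|\le C\vartheta^n .
$$
The Birkhoff averages of $h$ tend to $\mu(h)$ at $\mu$ almost every point, and at $\Pi(x)$ for Lebesgue almost every $x\in M$.
\end{proposition}

\begin{proof}
Let $W$ be a front over a cell, and let $m_n$ be the image under $T^n$ of its normalized measure. For $n\ge1$, these measures live on a fixed compact subset of $\Sigma/\Z^d$. By Theorem~\ref{th.gap}, they converge weakly to a probability measure that does not depend on $W$.

Theorem~\ref{th.growth} gives $m_n\{\delta<s\}\le C_Ws^{1/2}$, so the limit does not charge $\{\delta=0\}$. Hence $T$ is continuous almost everywhere and the limit is invariant. The functions $h\,U^ng$ are then continuous almost everywhere, so their integrals are given by the functional $\mu$. By Proposition~\ref{pr.LY} and Theorem~\ref{th.gap},
\begin{equation}\label{eq.corr}
\big\|h\,U\big(U^{n-1}g-\mu(g)\big)\big\|\le C\vartheta^n .
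\end{equation}
This gives the correlation bound. In particular, $\mu$ is ergodic.

Let $h$ be real with $\mu(h)=0$. By \eqref{eq.corr}, $|\la U^jh\cdot U^{j+n}h\ra_W|\le C_W\vartheta^n$ for all $j,n$. So the $n$th Birkhoff sum has second moment $O(n)$ on $W$. By the Borel--Cantelli lemma along the squares and the boundedness of $h$, the averages tend to zero almost everywhere on $W$. Apply this to the cells of each $W_q$ and integrate in $q$.
\end{proof}

For continuous $\phi$, define
\begin{equation}\label{eq.nu}
\nu(\phi)=\frac{\mu(\hat\phi)}{\mu(\tau)},\qquad J=\frac{\mu(q\circ T-q)}{\mu(\tau)} .
\end{equation}
The measure $\nu$ is the suspension of the invariant measure $\mu$, so it is invariant under $Y$. Continuity of the semiflow is not needed for this; see \cite[Section~3.2]{AB24}.

The map sending a phase point to its state after the first collision is a submersion almost everywhere. So almost every trajectory reaches a point of $\Sigma$ at which the Birkhoff averages of $\tau$, of $q\circ T-q$ and of $\hat\phi$ converge to their integrals, for $\phi$ in a countable dense set of $C^1$ functions. Since $\tau$ is bounded, the time averages of $\phi$ tend to $\nu(\phi)$, and $(q(t)-q(0))/t\to J$. The same holds $\nu$ almost everywhere. This proves Theorem~\ref{th.main}, except for its last item.

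\section{Stability and response of Lorentz gases}

In this section we finish the proof of Theorem~\ref{th.main} and prove Theorem~\ref{th.ohm}. Both rest on the uniformity of the constants in Theorem~\ref{th.gap}.

\subsection{Statistical stability}
Fix $\phi\in C^1$ and a front $W$ over a cell. Uniformly in $\omega$,
$$
\big|\mu_\omega(\hat\phi_\omega)-\la\hat\phi_\omega\circ T_\omega^n\ra_W\big|\le C\vartheta^n .
$$
For fixed $n$, the bounded functions $\hat\phi_\omega\circ T_\omega^n$ converge almost everywhere on $W$ to their unperturbed counterpart as $\omega\to\omega_0$. Hence $\mu_\omega(\hat\phi_\omega)$ is continuous at $\omega_0$. The case $\phi=1$ gives the continuity of $\mu_\omega(\tau_\omega)$. By \eqref{eq.nu}, $\nu_\omega\to\nu_{\omega_0}$.

For $\omega=\omega_0$, Liouville measure is invariant and almost every point lies in the basin of $\nu_{\omega_0}$. So the two measures coincide, and Theorem~\ref{th.main} is proved.

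\subsection{Ohm's law}
Consider \eqref{eq.thermo} with $\varphi=\id$. We follow the derivation by the Kawasaki formula in \cite{CELS93}. Let $\Delta(x)=q(\cT x)-q(x)$ be the displacement between collisions, and set $\bar\Delta=\mu(\tau)J$. These objects depend on $E$.

\begin{lemma}\label{le.decay}
For $H\in C^1(\R^d)$ and $n\ge0$,
$$
\Big|\int H(\Delta)\,(\Delta\circ\cT^n-\bar\Delta)\,d\mu_0\Big|\le C\vartheta^n\|H\|_{C^1},
$$
uniformly in small $E$. The norm is taken on a fixed ball containing the values of $\Delta$.
\end{lemma}

\begin{proof}
Split $q(Ty)-q(y)=h_1(y)+h_2(y)$ into the displacements before and after the collision. Both are weights. The function $g=h_2+Uh_1$ has bounded norm and $\mu(g)=\bar\Delta$. Also $\Delta\circ\cT^n=(U^{n-1}g)\circ\Pi$ for $n\ge1$.

Disintegrate $\mu_0$ over the position $q$. The conditional density on $W_q$ is a uniformly $C^1$ function of the direction. For fixed $q$, $H(\Delta)$ is a $C^1$ function of the next collision point. So their product is the restriction of a weight $h$ of norm at most $C\|H\|_{C^1}$. For $n\ge2$, apply \eqref{eq.weak} on $W_q$ to $h\,U(U^{n-2}g-\bar\Delta)$, and use Theorems~\ref{th.growth} and~\ref{th.gap}. The cases $n=0,1$ are trivial.
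\end{proof}

The vector field \eqref{eq.thermo} has divergence $-(d-1)\la E,v\ra$ on $\R^d\times\Sp$, and reflections preserve the flux. So $\cT$, which is a bijection mod $0$, has Jacobian $1-\sigma$ with respect to $\mu_0$, where
$$
\sigma=1-e^{-(d-1)\la E,\Delta\ra}.
$$
Changing variables, we get $\int\sigma\,d\mu_0=0$ and
$$
\int\Delta\circ\cT^n\,d\mu_0-\int\Delta\circ\cT^{n-1}\,d\mu_0=\int\sigma\,\Delta\circ\cT^n\,d\mu_0 .
$$
The force is even in $v$, so the dynamics is reversible and $\Delta\circ\iota\cT=-\Delta$. As $\iota$ preserves $\mu_0$, this gives $\int\Delta\,d\mu_0=-\int(1-\sigma)\Delta\,d\mu_0$. By Lemma~\ref{le.decay} with $H=1$, we have $\int\Delta\circ\cT^n\,d\mu_0\to\bar\Delta$. Altogether,
\begin{equation}\label{eq.kawa}
\mu(\tau)\,J(E)=\frac12\int\sigma\Delta\,d\mu_0+\sum_{n\ge1}\int\sigma\,\Delta\circ\cT^n\,d\mu_0 .
\end{equation}
Since $\sigma$ has zero mean, Lemma~\ref{le.decay} bounds the $n$th term by $C|E|\vartheta^n$.

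For $E=0$, set $\mathbf C_n=\int(\Delta\circ\cT^n)\otimes\Delta\,d\mu_0$. Here $\bar\Delta=0$, so $\|\mathbf C_n\|\le C\vartheta^n$. The substitution $x\mapsto\iota\cT^{n+1}x$ shows that $\mathbf C_n$ is symmetric. Hence the limit \eqref{eq.D} exists, and
$$
\bar\tau\,\mathbf D=\tfrac12\mathbf C_0+\sum_{n\ge1}\mathbf C_n .
$$
As $E\to0$, the functions $\Delta\circ\cT^n$ converge almost everywhere to their values at $E=0$. So each integral in \eqref{eq.kawa} equals $(d-1)\mathbf C_nE+o(|E|)$, and the uniform bound allows us to sum over $n$. Moreover, $\mu(\tau)\to\bar\tau$ by the previous subsection, because at $E=0$ the return time is cohomologous to the free path. This proves
$$
J(E)=(d-1)\,\mathbf DE+o(|E|).
$$

Suppose that $\la e,\mathbf De\ra=0$ for some $e\ne0$. Since $\sum n\|\mathbf C_n\|<\infty$, the Birkhoff sums of $\la e,\Delta\ra$ at $E=0$ are bounded in $L^2(\mu_0)$. Hence $\la e,\Delta\ra=H\circ\cT-H$ for a real periodic function $H\in L^2(\mu_0)$. Then $\exp(it(\la e,q\ra-H))$ is invariant and quasi-periodic with $\mathbf k=te$. For small $t\ne0$ it is not constant, which contradicts Proposition~\ref{pr.eigen}. So $\mathbf D$ is positive definite.

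\subsection{Singularity of the steady state}
For small $E\ne0$, Ohm's law shows that the rate of volume contraction $s=(d-1)\la E,J(E)\ra$ is positive. The Jacobian of $Y_n$ with respect to volume is $\exp(-(d-1)\la E,q(n)-q(0)\ra)$. Let $A_n$ be the set of points near which $Y_n$ is smooth and at which this Jacobian is less than $e^{-sn/2}$.

By Theorem~\ref{th.main}(1), $\nu(A_n)\to1$, and by invariance $\nu(Y_nA_n)\to1$. On the other hand, $\vol(Y_nA_n)\le Ce^{-sn/2}$. So the set of points that lie in infinitely many $Y_nA_n$ has full $\nu$ measure and zero volume. This completes the proof of Theorem~\ref{th.ohm}.

\end{document}
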